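# Pluricanonical forms in positive and mixed characteristic: deformation invariance, subadditivity, and abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the following results in every dimension and for every prime $p$. The canonical volume and the numerical Kodaira dimension $\kappa_\sigma$ are constant in smooth projective families in positive and mixed characteristic. Nakayama's numerical form of Iitaka's inequality holds in characteristic $p$ when the generic fibre is smooth, and a version of it holds for arbitrary morphisms to abelian varieties. A smooth projective variety with $\kappa_\sigma=0$ has $\kappa=0$ and surjective Albanese morphism. Consequently, a smooth projective variety is birational to an abelian variety, ordinary or not, if and only if $\kappa_\sigma=0$ and $b_1=2\dim X$.

## 1. Introduction

Kawamata [Ka] proved that a smooth complex projective variety is birational to an abelian variety if and only if $\kappa(X)=0$ and $b_1(X)=2\dim X$. Hacon, Patakfalvi and Zhang [HPZ] proved two versions in characteristic $p$. The first characterizes *ordinary* abelian varieties by $\kappa_S(X)=0$ and $b_1(X)=2\dim X$, where $\kappa_S$ is the Frobenius stable Kodaira dimension. The second covers all abelian varieties, but assumes that the Albanese morphism is generically finite. They ask whether the second has a cohomological form like the first.

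The obstacle is that the Frobenius trace may kill every pluricanonical form. The same obstacle stands in the way of two more basic theorems of complex geometry: Siu's deformation invariance and the positivity of the relative canonical divisor. We get around it at the cost of twisting by one fixed divisor. We use neither resolution of singularities nor the minimal model program.

For a divisor $L$ on a projective variety, $\kappa_\sigma(L)$ is the largest integer $j\ge0$ such that
$$\limsup_{m\to\infty} h^0(mL+H)/m^j>0$$
for some ample $H$. It is $-\infty$ if there is no such $j$ [Na]. Put $\kappa_\sigma(X)=\kappa_\sigma(K_X)$. Then $\kappa(X)\le\kappa_\sigma(X)$, and the abundance conjecture predicts equality. Moreover, $\kappa_\sigma(X)=\dim X$ exactly when $X$ is of general type.

### Results

**Theorem A.** *Let $R$ be a discrete valuation ring of residue characteristic $p>0$. Let $X\to\operatorname{Spec}R$ be smooth and projective, with geometrically connected special fibre $X_0$ and generic fibre $X_\eta$. Write $K=K_{X/R}$. There are an ample divisor $H$ and an integer $b\geq1$, with $K+bH$ globally generated on $X_0$, such that for all $m,c\ge0$ every section in the image of*
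$$H^0(X_0,mK+cH)\otimes H^0(X_0,K+bH)\longrightarrow H^0\big(X_0,(m+1)K+(c+b)H\big)$$
*extends to $X$. Consequently*
$$\operatorname{vol}(K_{X_0})=\operatorname{vol}(K_{X_\eta}),\qquad \kappa_\sigma(X_0)=\kappa_\sigma(X_\eta).$$

Thus being of general type, and having pseudo-effective canonical divisor, are deformation invariant. By semicontinuity,
$$\kappa(X_\eta)\le\kappa(X_0)\le\kappa_\sigma(X_0)=\kappa_\sigma(X_\eta).$$
So the Kodaira dimension itself is invariant whenever $\kappa(X_\eta)=\kappa_\sigma(X_\eta)$. This covers, for example, all families of threefolds in mixed characteristic.

In the remaining theorems the ground field $k$ is algebraically closed of characteristic $p>0$.

**Theorem B.** *Let $f:X\to Y$ be a surjective morphism of projective varieties, with $X$ normal and $Y$ smooth. Assume that the geometric generic fibre $X_{\bar\eta}$ is smooth and connected. There are an ample divisor $H$ and a Weil divisor $E$ on $X$ such that*
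$$h^0(X,mK_{X/Y}+cH+E+f^*N)\ \ge\ h^0(X_{\bar\eta},mK_{X_{\bar\eta}}+cH)\cdot h^0(Y,N)$$
*for all $m,c\ge0$ and all divisors $N$ on $Y$. In particular, if $X$ is smooth:*

1. *$K_{X/Y}$ is pseudo-effective whenever $K_{X_{\bar\eta}}$ is;*
2. *$\kappa_\sigma(X)\ge\max\{\kappa_\sigma(X_{\bar\eta})+\kappa(Y),\ \kappa(X_{\bar\eta})+\kappa_\sigma(Y)\}$;*
3. *$X$ is of general type whenever $Y$ and $X_{\bar\eta}$ are.*

Over abelian varieties we need no hypothesis on the singularities of the fibres.

**Theorem C.** *Let $a:X\to A$ be a morphism from a smooth projective variety to an abelian variety. Let $Y=a(X)$, and let $X_\eta$ be the generic fibre of $X\to Y$. Let $A_0$ be the largest abelian subvariety with $Y+A_0=Y$, let $a':X\to A/A_0$ be the induced map, and let $\Theta'$ be ample on $A/A_0$.*

*If $K_X|_{X_\eta}$ is pseudo-effective, then $jK_X-a'^*\Theta'$ is pseudo-effective for some $j\ge1$, and*
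$$\kappa_\sigma(X)\ \ge\ \kappa_\sigma(K_X|_{X_\eta})+\dim (Y/A_0).$$

**Theorem D.** *Let $X$ be a smooth projective variety.*

1. *If $\kappa_\sigma(X)=0$, then $\kappa(X)=0$ and the Albanese morphism is surjective. In particular $b_1(X)\le2\dim X$.*
2. *$X$ is birational to an abelian variety if and only if $\kappa_\sigma(X)=0$ and $b_1(X)=2\dim X$.*

Theorem D gives a cohomological characterization of the kind sought in [HPZ]. We do not prove it under the a priori weaker hypothesis $\kappa(X)=0$. That version is now reduced to the case "$\kappa=0\Rightarrow\kappa_\sigma=0$" of abundance.

### Previous results

*Deformations.* In characteristic zero the plurigenera are invariant [Si, Pă]. This fails in positive and mixed characteristic [KU]. For pairs it can fail for all sufficiently divisible $m$ [Br]. The Kodaira dimension is invariant for surfaces [KU], and there are results for log surfaces [EH, BBS]. In arbitrary dimension, invariance of the volume is immediate when $K_{X_0}$ is nef. To my knowledge it was open in general.

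*Subadditivity.* In characteristic zero, Theorem B is due to Nakayama [Na], building on work of Fujita, Kawamata and Viehweg. In characteristic $p$, Patakfalvi proved semipositivity under relative nefness [Pat1], and pseudo-effectivity of $K_{X/Y}$ for non-uniruled fibres [Pat2]. Ejiri [Ej] proved Nakayama-type inequalities when the generic fibre has nef canonical divisor. These papers allow certain singular fibres. For smooth fibres, Theorem B removes both nefness and non-uniruledness. Some hypothesis on the geometric generic fibre is necessary [CEKZ].

*Albanese morphisms.* Surjectivity was known when $\kappa_S=0$, and when $\kappa=0$ and the morphism is generically finite [HPZ]; see [Bau] for refinements. It was also known when $-K_X$ is nef [EP]. Fan and Zhang [FZ] recently proved, among other things, that $K_X\equiv0$ implies $K_X\sim_{\mathbb Q}0$. Theorem D(1) extends these two statements about $K_X\equiv 0$ to numerical dimension zero, without assuming that a minimal model exists.

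### The method

The Frobenius trace is surjective on sections of sufficiently ample adjoint divisors (compare [Sc]), and it satisfies $\operatorname{Tr}(s^pv)=s\operatorname{Tr}(v)$. So we follow the whole space $s\cdot H^0(B)$, with $B$ sufficiently ample, instead of a single pluricanonical form $s$. We add one copy of $K$ at a time. After $m$ steps, an $m$-canonical form $s$ lets us return to the original $B$. This is the induction in Păun's proof of Siu's theorem [Pă], with Frobenius in place of the Ohsawa–Takegoshi theorem.

## 2. The induction

We write $F$ for absolute Frobenius. Fix the following data.

- An integral scheme $V$ of characteristic $p$ with finite Frobenius, projective over a Noetherian ring. Ampleness and nefness on $V$ are relative to this ring.
- An abelian group $\Lambda$ with a homomorphism $L\mapsto L_V$ to the Cartier divisors of $V$. We put $\Gamma(L)=H^0(V,\mathcal O_V(L_V))$, viewed inside the function field of $V$. A product of two subgroups of this field means the additive span of the products.
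- An element $H\in\Lambda$ with $H_V$ very ample and $\Gamma(H)^c=\Gamma(cH)$ for all $c\ge1$.
- An element $D\in\Lambda$, a power $q=p^{e_0}>1$, and an additive endomorphism $\Phi$ of the function field. We require that $\Phi(u^qv)=u\Phi(v)$ and that $\Phi$ maps the sheaf $\mathcal O_V(D_V)$ onto itself.

The basic example is a smooth variety over a perfect field, with $D=K_V$ and $\Phi=\operatorname{Tr}$ the Frobenius trace, or Cartier operator. Smooth varieties are strongly $F$-regular. That is, for every effective divisor $Z$,
$$\operatorname{Tr}^e:F^e_*\mathcal O(K-Z)\to\mathcal O(K)\quad\text{is surjective for }e\gg0. \tag{2.1}$$

Let $\mathcal K$ be the kernel of $\Phi:F^{e_0}_*\mathcal O(D_V)\to\mathcal O(D_V)$. By Fujita vanishing [Ke, Theorem 1.5] and Castelnuovo–Mumford regularity, we can fix $b\ge1$ with the following property. Whenever $(B-bH)_V$ is nef, $B_V$ is very ample, $(D+B)_V$ is globally generated, and $H^1(V,\mathcal K(B_V))=0$.

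Call such $B\in\Lambda$ *sufficiently ample*. The vanishing gives $\Phi(\Gamma(D+qB))=\Gamma(D+B)$. Since $qB$ is again sufficiently ample,
$$\Phi^e\big(\Gamma(D+q^eB)\big)=\Gamma(D+B)\qquad\text{for all }e\ge1. \tag{2.2}$$

**Proposition 2.1.** *Let $W(L)\subseteq\Gamma(L)$, for $L\in\Lambda$, be subgroups satisfying:*

- **(W1)** *$W(L)W(M)\subseteq W(L+M)$.*
- **(W2)** *$W(H)=\Gamma(H)$.*
- **(W3)** *If $B$ is sufficiently ample, $s\in\Gamma(M)$, and $s^\ell\,\Gamma(\ell B)\subseteq W(\ell(M+B))$ for some $\ell\ge1$, then $s\,\Gamma(D+B)\subseteq W(D+M+B)$.*

*Then, for all $m,c\ge0$,*
$$\Gamma(mD+cH)\,\Gamma(D+bH)\subseteq W\big((m+1)D+(c+b)H\big).$$

*Proof.* Put $M=mD+cH$ and let $0\neq s\in\Gamma(M)$. Choose $\ell\ge1$ so large that, with $a=\ell b$, the elements $aH+jD$ are sufficiently ample for $0\le j\le m$. We show by induction on $i\geq 0$ that
$$s^i\,\Gamma(aH)\subseteq W(iM+aH). \tag{2.3}$$
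The case $i=0$ follows from (W1) and (W2).

Assume (2.3) for $i$. Multiplying $c$ times by $\Gamma(H)=W(H)$ gives the case $j=0$ of
$$s^i\,\Gamma\big((a+c)H+jD\big)\subseteq W\big(iM+(a+c)H+jD\big).$$
For $j<m$, apply (W3) with exponent $1$ to the section $s^i$ and to $B=(a+c)H+jD$. This passes from $j$ to $j+1$. At $j=m$ we obtain
$$s^i\,\Gamma(M+aH)\subseteq W((i+1)M+aH).$$
Since $s\,\Gamma(aH)\subseteq\Gamma(M+aH)$, this proves (2.3) for $i+1$.

For $i=\ell$, the inclusion (2.3) is the hypothesis of (W3) for $s$ and $B=bH$. Its conclusion is the assertion. ∎

The next lemma supplies (W3) for Theorems B and C. The index $t$ will measure how much positivity must be borrowed from the base.

**Lemma 2.2.** *Suppose that each $\Gamma(L)$ has an increasing family of subgroups $\Gamma(L)_t$, indexed by $0\le t\in\mathbb Z[1/p]$, such that:*

- **(F1)** *$\Gamma(L)_t\,\Gamma(M)_{t'}\subseteq\Gamma(L+M)_{t+t'}$.*
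- **(F2)** *$\Gamma(H)_0=\Gamma(H)$, and for each $L$ we have $\Gamma(L)_t=\Gamma(L)$ for $t\gg0$.*
- **(F3)** *$\Phi(\Gamma(D+qL)_t)\subseteq\Gamma(D+L)_{t/q}$.*

*Then $W(L)=\bigcap_{t>0}\Gamma(L)_t$ satisfies (W1)–(W3).*

*Proof.* Only (W3) needs proof. With its notation, put $L=M+B$ and
$$U_N=s^N\,\Gamma(D+NB)\subseteq\Gamma(D+NL).$$
Since $B_V$ is very ample, Serre vanishing gives $N_0$ such that
$$\Gamma(D+NB)\,\Gamma(\ell B)=\Gamma(D+(N+\ell)B)\qquad(N\ge N_0).$$
Thus $U_{N+\ell}\subseteq U_N\,W(\ell L)$ for $N\ge N_0$.

Choose $t$ with $U_N\subseteq\Gamma(D+NL)_t$ for $N_0\le N<N_0+\ell$. We have $W(\ell L)^i\subseteq W(i\ell L)\subseteq\Gamma(i\ell L)_1$ for every $i\geq1$. Hence $U_N\subseteq\Gamma(D+NL)_{t+1}$ for *all* $N\ge N_0$. By (2.2) and (F3), for $e\gg0$,
$$s\,\Gamma(D+B)=\Phi^e(U_{q^e})\subseteq\Gamma(D+L)_{(t+1)/q^e}.$$
Let $e\to\infty$. ∎

We also record two standard facts.

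**Lemma 2.3.** *Let $X$ be a smooth projective $n$-fold over $k$, and let $H$ be very ample.*

1. *For a line bundle $\mathcal L$, the sheaf $F^e_*\mathcal L\otimes\mathcal O((n+1)H)$ is globally generated for $e\gg0$.*
2. *If $L$ is a pseudo-effective divisor, then $H^0(K_X+L+(n+2)H)\ne0$. In particular, pseudo-effectivity is equivalent to $\kappa_\sigma\ge0$.*

*Proof.* The sheaf in (1) is $0$-regular for $e\gg0$, by Serre vanishing. For (2), take a nonzero section $u$ of $p^e(L+H)$ with $e\gg0$. Then $v\mapsto\operatorname{Tr}^e(uv)$ is a nonzero map $F^e_*\omega_X\to\omega_X(L+H)$. Apply (1). ∎

## 3. Proof of Theorem A

We use the following consequence of Bhatt's vanishing theorem [Bh]. Its use for lifting sections follows [BMP+].

**Theorem 3.1.** *Let $(R,\mathfrak m)$ be a complete discrete valuation ring of residue characteristic $p>0$. Let $X'$ be integral, flat and projective over $R$, of relative dimension $n$. Let $\mathcal N$ be a semiample line bundle that is big on the generic fibre. Then every $R$-torsion class in $H^n(X',\mathcal N^{-1})$ vanishes on some finite surjective cover of $X'$ by a normal integral scheme.*

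Indeed, let $X'^+$ be the absolute integral closure. By [BMP+, Corollary 3.7],
$$H^iR\Gamma_{\mathfrak m}R\Gamma(X'^+,\mathcal N^{-1})=0\qquad\text{for }i<\dim X'=n+1.$$
A torsion class in $H^n$ comes from $H^nR\Gamma_{\mathfrak m}$. It therefore vanishes on $X'^+$, and hence on a finite cover.

### Set-up

Let $n\ge1$ be the relative dimension of $X$. Choose a sufficiently high multiple $H$ of an ample divisor. By flat base change we may assume that $R$ is complete with algebraically closed residue field $k$.

In Section 2 take $V=X_0$, $D=K$ and $\Phi=\operatorname{Tr}$. Let $\Lambda$ be the group of divisors on $X$ whose support does not contain $V$. Every divisor class has such a representative, since $V$ is principal. Put
$$W(L)=\operatorname{im}\big(H^0(X,L)\to H^0(V,L)\big).$$
Conditions (W1) and (W2) hold. We must prove (W3).

**Lemma 3.2.** *Let $B$ be sufficiently ample, and let $g:V'\to V$ be a finite surjective morphism from a variety. Then $H^n(V,-B)\to H^n(V',-g^*B)$ is injective.*

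*Proof.* The map $\mathcal O_V\to g_*\mathcal O_{V'}$ splits generically. So, for some effective divisor $Z$, the inclusion $\mathcal O_V\to\mathcal O_V(Z)$ factors through $g_*\mathcal O_{V'}$.

If $g^*\zeta=0$, then $g^*F^{e*}\zeta=0$ for every $e$. Thus $\zeta$ maps to zero in $H^n(V,-p^eB+Z)$. By Serre duality it suffices to find $e$ for which
$$\operatorname{Tr}^e:H^0(V,K+p^eB-Z)\to H^0(V,K+B)$$
is surjective. Choose $e_1$ as in (2.1). For $e_2\gg0$, Serre vanishing shows that $\operatorname{Tr}^{e_1}$ maps $H^0(K+p^{e_1+e_2}B-Z)$ onto $H^0(K+p^{e_2}B)$. Now apply (2.2). ∎

### Verification of (W3)

Let $0\ne s\in\Gamma(M)$ have zero divisor $S\subset V$. Put $L=M+B$, and assume that $s^\ell\Gamma(\ell B)\subseteq W(\ell L)$.

Let $Q=H^n(X,-L)$. Duality and base change in top degree give compatible identifications
$$H^0(X,K+L)=\operatorname{Hom}_R(Q,R),\qquad H^0(V,K+L)=\operatorname{Hom}_R(Q,k).$$
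So a section on $V$ extends exactly when it annihilates the torsion submodule of $Q$. It therefore suffices to prove that
$$s\cdot\xi|_V=0\ \text{ in }H^n(V,-B)\qquad\text{for every torsion class }\xi\in Q. \tag{3.1}$$

Lift a basis of $s^\ell\Gamma(\ell B)$ to $H^0(X,\ell L)$, and let $I$ be the base ideal of the lifts. Since $|\ell B|$ is free on $V$, we have $I\mathcal O_V=\mathcal O_V(-\ell S)$. This ideal is invertible, so the strict transform of $V$ in $\widetilde X=\operatorname{Bl}_IX$ is isomorphic to $V$.

The lifts define a morphism $\widetilde X\to\mathbb P^r_R$. On the strict transform it is the embedding given by $|\ell B|$. Its image is flat over $R$ and has special fibre of dimension at least $n$. Hence the morphism is generically finite onto its image.

Cover $\widetilde X$ by finitely many open sets on which $I\mathcal O_{\widetilde X}$ is principal. Adjoin $\ell$-th roots of the generators to the function field, and normalize. This gives $\pi:X'\to X$, with $X'$ finite over $\widetilde X$, and an effective Cartier divisor $E$ such that $I\mathcal O_{X'}=\mathcal O(-\ell E)$. The divisor $N=\pi^*L-E$ is semiample and big on the generic fibre, because $\ell N$ is the pull-back of the hyperplane class of $\mathbb P^r_R$.

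The image of $\pi^*\xi$ under
$$H^n(X',-\pi^*L)\to H^n(X',-\pi^*L+E)=H^n(X',-N)$$
is torsion. By Theorem 3.1 we may replace $X'$ by a finite cover and assume that this image is zero.

Let $V'$ be the normalization of a component of the preimage of the strict transform of $V$ that dominates $V$. Then $g:V'\to V$ is finite and surjective. We have $\ell E|_{V'}=\ell g^*S$, so $E|_{V'}=g^*S$. Restricting the vanishing to $V'$ gives $g^*(s\cdot\xi|_V)=0$. Lemma 3.2 now gives (3.1), which proves (W3).

### Conclusion

Proposition 2.1 gives the extension statement. Since $\Gamma(K+bH)\ne0$ and $\dim_kW(L)=h^0(X_\eta,L)$, we obtain
$$h^0(X_\eta,mK+cH)\le h^0(X_0,mK+cH)\le h^0\big(X_\eta,(m+1)K+(c+b)H\big).$$
Multiples of $H$ suffice to compute $\kappa_\sigma$, so the numerical dimensions agree. For $c=0$, the right side is $h^0(X_\eta,(m+1)K)+O(m^{n-1})$. So the volumes agree. ∎

## 4. Proof of Theorem B

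Let $\Omega$ be the perfect closure of $k(Y)$, and let $V=X_\eta\otimes\Omega$. Let $\Lambda$ be the group of Weil divisors on $X$. Put $D=K_{X/Y}$, and let $\Phi$ be the Cartier operator of the smooth $\Omega$-variety $V$. Let $H$ be a sufficiently high multiple of an ample divisor.

Write $\mathcal E_L=f_*\mathcal O_X(L)$, so that $\Gamma(L)=\mathcal E_L\otimes\Omega$. Fix an effective very ample divisor $H_Y$ on $Y$. Let $\phi_e:Y_e\to Y$ be the normalization in $k(Y)^{1/p^e}$, which we may identify with $F^e:Y\to Y$.

Define $\Gamma(L)_t$ to be the $\Omega$-span of the generic germs of the sections in
$$H^0\big(Y_e,\ \phi_e^*\mathcal E_L\otimes\mathcal O(t\,\phi_e^*H_Y)\big),$$
over all $e$ with $p^et\in\mathbb Z$. Multiplication of sections gives (F1), and Serre's theorems give (F2).

For (F3), the Frobenius trace on the smooth locus of $X$ extends by normality to a map $F_*\mathcal O_X(K_X+pL)\to\mathcal O_X(K_X+L)$. Pushing forward gives
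$$F_*(\omega_Y\otimes\mathcal E_{D+pL})\to\omega_Y\otimes\mathcal E_{D+L}.$$
The Frobenius of $Y$ is finite and flat, and $F^!(\omega_Y\otimes\mathcal E)=\omega_Y\otimes F^*\mathcal E$. By adjunction we obtain an $\mathcal O_Y$-linear map
$$\gamma:\mathcal E_{D+pL}\to F^*\mathcal E_{D+L}.$$
By transitivity of traces, the generic stalk of $\gamma$ is the trace of the relative Frobenius of $X_\eta/k(Y)$. After extending scalars to $\Omega$ and identifying $u\otimes\lambda$ in the target with $\lambda^{1/p}u$, it becomes $\Phi$.

Now $F^{e*}\gamma$ sends global sections of $(F^{e*}\mathcal E_{D+pL})(iH_Y)$ to global sections of $(F^{(e+1)*}\mathcal E_{D+L})(iH_Y)$. The former have index $t=i/p^e$ and the latter have index $i/p^{e+1}$. This proves (F3), so Lemma 2.2 and Proposition 2.1 apply.

We next descend from $Y_e$ to $Y$. Put $G=K_Y+(\dim Y+2)H_Y$.

**Claim.** *Every $u\in H^0(X_\eta,L)\cap W(L)$ lies in the $k(Y)$-span of $H^0(X,L+f^*G)$.*

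Put $\mathcal E=\mathcal E_L(H_Y)$. Since $u\in\Gamma(L)_1$, for $e\gg0$ we can write $u=\sum\lambda_i\sigma_i$, with $\lambda_i\in k(Y_e)$ and $\sigma_i\in H^0(Y_e,\phi_e^*\mathcal E)$. Each $\sigma_i$ defines a map
$$\psi_i:\phi_{e*}\omega_{Y_e}\xrightarrow{\ \sigma_i\ }\phi_{e*}\omega_{Y_e}\otimes\mathcal E\xrightarrow{\ \operatorname{Tr}^e\ }\omega_Y\otimes\mathcal E.$$
Choose a rational top form $\alpha$ on $Y_e$ with $\operatorname{Tr}^e\alpha\ne0$. Then $\sum\psi_i(\lambda_i\alpha)=\operatorname{Tr}^e(\alpha)\otimes u$. By Lemma 2.3(1), the source of $\psi_i$ is globally generated after twisting by $(\dim Y+1)H_Y$. The claim follows.

Put $E=K_{X/Y}+bH+f^*G$, and fix $0\ne\theta\in H^0(X_\eta,D+bH)$. By Proposition 2.1 and the claim, the $k(Y)$-span of $H^0(X,mD+cH+E)$ contains $\theta\cdot H^0(X_\eta,mD+cH)$. So there are $h^0(X_{\bar\eta},mD+cH)$ global sections that are linearly independent over $k(Y)$. Their products with a basis of $H^0(Y,N)$ are linearly independent over $k$. This proves the inequality.

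For (1), take $N=0$ and use Lemma 2.3(2) on the fibre.

For (2), take $N=mK_Y+N_0$, with $N_0$ sufficiently ample and $c$ large. If $\kappa(Y)\ge0$, then $h^0(mK_Y+N_0)\ge Cm^{\kappa(Y)}$ for some $C>0$ and *all* large $m$. The same holds on the fibre, and both inequalities follow. Statement (3) is a special case of (2). ∎

## 5. Proof of Theorem C

For a vector bundle $\mathcal E$ and a $\mathbb Q$-divisor $\xi$, say that $\mathcal E\langle\xi\rangle$ is *nef* if $\mathcal O_{\mathbb P(\mathcal E)}(1)+\xi$ is nef. Nefness is preserved by quotients, extensions and tensor products [Bar]. It can be tested after a finite surjective pull-back.

We need one property special to abelian varieties:

$(*)$ *For a vector bundle $\mathcal E$ on $A$, the bundle $F^{e*}F^e_*\mathcal E$ is an iterated extension of copies of $\mathcal E$.*

Indeed, the fibre product of $F^e$ with itself is $A\times A[F^e]$, where $A[F^e]$ is the Frobenius kernel. Use flat base change, and filter by the powers of the maximal ideal of $A[F^e]$.

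### 5.1. The filtration

Let $a:X\to A$ be a morphism from a smooth projective variety, and let $y$ be a scheme point of $a(X)$. Let $G$ be a divisor on $A$ such that $a^*\mathcal O(G)$ has a nonzero section. Let $\Theta$ be very ample on $A$. We may assume that the supports of $G$ and $\Theta$ avoid $y$.

Choose $g\in k(X)^\times$ with $\Delta=\operatorname{div}(g)+a^*G\ge0$. By (2.1), choose $q=p^{e_0}>1$ such that $\operatorname{Tr}^{e_0}$ maps $\mathcal O(K_X-\Delta)$ onto $\mathcal O(K_X)$. Set
$$V=X\times_A\operatorname{Spec}\mathcal O_{A,y},\qquad \Phi(u)=\operatorname{Tr}^{e_0}(gu),\qquad \varepsilon=\frac1{q-1}.$$
The function $g$ defines $\Delta$ on $V$, so $\Phi$ maps $\mathcal O_V(K_X)$ onto itself.

Let $\Lambda=\operatorname{Div}(X)\oplus\mathbb Q$, with $(L,\lambda)_V=L|_V$. Put $D=(K_X,\varepsilon)$. Let $H$ be a sufficiently high multiple of an ample divisor on $X$, identified with $(H,0)$. We have $\Gamma(L,\lambda)=(a_*\mathcal O(L))_y$.

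Define $\Gamma(L,\lambda)_t$ as the union of the images of the stalks $\mathcal E_y$, over all maps
$$\mathcal E\to a_*\mathcal O(L),\qquad \mathcal E\text{ a vector bundle on }A\text{ with }\mathcal E\langle\lambda G+t\Theta\rangle\text{ nef}.$$
Direct sums show that this is a subgroup. Tensor products give (F1), and Serre's theorems give (F2).

To check (F3), take a map $\mathcal E\to a_*\mathcal O(K_X+qL)$ with $\mathcal E\langle(\varepsilon+q\lambda)G+t\Theta\rangle$ nef. Multiplication by $g$ followed by the trace gives a map
$$\mathcal E'=F^{e_0}_*\big(\mathcal E(-G)\big)\to a_*\mathcal O(K_X+L).$$
Its image at $y$ is $\Phi$ of the image of $\mathcal E_y$. By $(*)$, the pull-back of $\mathcal E'\langle(\varepsilon+\lambda)G+(t/q)\Theta\rangle$ under $F^{e_0}$ is an iterated extension of copies of
$$\mathcal E\langle(q\varepsilon-1+q\lambda)G+t\Theta\rangle.$$
This is nef because $q\varepsilon-1=\varepsilon$. So (F3) holds, and Lemma 2.2 and Proposition 2.1 apply.

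**Proposition 5.1.** *In this setting, let $Z\subseteq X$ be a smooth subvariety whose generic point $\zeta$ maps to $y$. Suppose that for every $m\ge1$, some positive multiple of $mK_X+H$ has a section on $V$ that does not vanish at $\zeta$. Then $(K_X+\varepsilon a^*G)|_Z$ is pseudo-effective.*

*Proof.* Fix $m$. For arbitrarily large $i$, there is a section $s$ of $i(mK_X+H)$ on $V$ that does not vanish at $\zeta$. Choose $\theta\in\Gamma(D+bH)$ not vanishing at $\zeta$. Put
$$L=(im+1)K_X+(i+b)H,\qquad \xi=(im+1)\varepsilon G+\Theta.$$
Proposition 2.1, applied to $s\theta$, gives a map $a^*\mathcal E\to\mathcal O(L)$ that is surjective at $\zeta$, with $\mathcal E\langle\xi\rangle$ nef.

Restrict this map to $Z$ and blow up the ideal defined by its image. The pull-back of $L+a^*\xi$ is then a nef class plus an effective divisor. So $(L+a^*\xi)|_Z$ is pseudo-effective. Divide by $im$, let $i\to\infty$, and then let $m\to\infty$. ∎

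### 5.2. Restriction to the diagonal

We now take the notation of Theorem C. Put $A'=A/A_0$ and $Y'=Y/A_0$. The stabilizer of $Y'$ is finite. We use the difference map familiar from the Bogomolov conjecture [Zh]:
$$\delta:A'^r\to A'^{r-1},\qquad(y_1,\dots,y_r)\mapsto(y_2-y_1,\dots,y_r-y_1).$$
The fibre of $\delta|_{Y'^r}$ through $(y_1,\dots,y_r)$ is set-theoretically $\bigcap_i(Y'-y_i)$. By Noetherianity, this intersection equals the stabilizer for suitable $r\ge2$ and $y_i\in Y'$. For this $r$, the map $\delta|_{Y'^r}$ is generically finite onto its image.

By Kodaira's lemma, for a sufficiently ample $\Theta''$ on $A'^{r-1}$, the line bundle
$$\delta^*\Theta''-\sum_{i=1}^r\operatorname{pr}_i^*\Theta'$$
has a nonzero section on $Y'^r$. Let $G$ be its pull-back to $A^r$. Since $X^r\to Y'^r$ is surjective, the pull-back of $G$ to $X^r$ has a nonzero section.

Apply Proposition 5.1 to $X^r\to A^r$, to the small diagonal $Z\cong X$, and to the ample divisor $\sum\operatorname{pr}_i^*H$, with $H$ a high multiple of an ample divisor on $X$. To check the hypothesis, note that a multiple of $mK_X+H$ has a nonzero section $s$ on $X_\eta$. This section extends over $a^{-1}(U)$ for some open neighbourhood $U\subseteq A$ of $\eta$. Then $s^{\boxtimes r}$ is defined over $U^r$ and does not vanish at the generic point of $Z$.

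The map $\delta$ is constant on the diagonal. Hence the pseudo-effective class given by Proposition 5.1 is $r(K_X-\varepsilon a'^*\Theta')$. This proves the first assertion, with $j=q-1$.

### 5.3. Counting sections

Apply §5.1 to $X$ itself, with $y=\eta$, $G=0$, $g=1$ and $q=p$. Then $V=X_\eta$, and the second coordinate of $\Lambda$ plays no role. Put $B=bH$ and $d=\dim A$.

**Claim.** *If $u\in W(L)$, then $u\,\Gamma(K_X+B)$ lies in the $k(Y)$-span of $H^0(X,K_X+B+L+(d+3)a^*\Theta)$.*

Choose $\mathcal E\to a_*\mathcal O(L)$ whose image at $\eta$ contains $u$, with $\mathcal E(\Theta)$ nef. Then $\mathcal E(2\Theta)$ is ample, so its high symmetric powers are globally generated. For $e\gg0$, global sections also span $\Gamma(K_X+p^eB)$. Hence $u^{p^e}\Gamma(K_X+p^eB)$ lies in the span of the global sections of
$$a_*\mathcal O\big(K_X+p^e(B+L+2a^*\Theta)\big).$$
Through the trace, each such section gives a map
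$$F^e_*\mathcal O_A\to a_*\mathcal O(K_X+B+L+2a^*\Theta).$$
By (2.2), the sum of the images of these maps at $\eta$ contains $u\,\Gamma(K_X+B)$. Lemma 2.3(1) proves the claim.

By the claim and Proposition 2.1, there is a fixed divisor $E_0$ such that $mK_X+cH+E_0$ has $h^0(X_\eta,mK_X+cH)$ global sections that are independent over $k(Y)$. By §5.2 and Lemma 2.3(2), there is a fixed divisor $E_1$ such that $m(jK_X-a'^*\Theta')+E_1$ has a nonzero section for every $m$. Multiplying, and using $k(Y')\subseteq k(Y)$, gives
$$h^0\big(X,(j+1)mK_X+cH+E_0+E_1\big)\ge h^0(X_\eta,mK_X+cH)\cdot h^0(Y',m\Theta').$$
The last factor grows like $m^{\dim Y'}$. This proves Theorem C. ∎

## 6. Proof of Theorem D

We use the divisorial Zariski decomposition $L=P_\sigma(L)+N_\sigma(L)$ of a pseudo-effective divisor on a smooth projective variety ([Na, Chapter III]; see [CHMS] for characteristic $p$). It has the following properties.

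- The coefficient of a prime divisor in $N_\sigma(L)$ is the limit, as $\epsilon\to0$, of the asymptotic order of vanishing of $L+\epsilon H$ along it. It depends only on the numerical class of $L$.
- The components of $N_\sigma(L)$ are numerically independent.
- $P_\sigma(L)$ is a limit of positive multiples of classes of linear systems without fixed components.
- If $\kappa_\sigma(L)=0$, then $L\equiv N_\sigma(L)$. This is the main theorem of [CHMS].

**Proposition 6.1.** *If $\kappa_\sigma(X)=0$, then $K_X\sim_{\mathbb Q}N_\sigma(K_X)$. In particular $\kappa(X)=0$.*

*Proof.* Let $n=\dim X\geq 1$ and $N=N_\sigma(K_X)$. We have $K_X\equiv N$, and $N$ is rational because its components are numerically independent. Choose $m>0$ such that $mN$ is integral and $P=mK_X-mN$ is algebraically trivial. Suppose that $P$ is not torsion.

*Step 1: reduction to a curve over $\overline{\mathbb F}_p$.* Spread $X$, $mN$ and $P$ out over an affine variety $T$ over $\overline{\mathbb F}_p$. We may assume that the family is smooth and projective with geometrically connected fibres, and that $mN$ is a relative effective divisor. We may also assume that $\operatorname{Pic}^0(X)_{\rm red}$ spreads out to an abelian subscheme $\mathcal B$ of the relative Picard scheme, of constant $p$-rank. Then $P$ is a section of $\mathcal B$.

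We claim that $P$ is non-torsion on some integral curve in $T$. Suppose not. Fix a closed point $t_0$. The point $P(t_0)$ is defined over a finite field, so it has finite order $\ell$. Any other closed point lies on an integral curve $C$ through $t_0$, and $\ell P|_C$ is a section of $\mathcal B[i]$ for some $i$.

The group scheme $\mathcal B[i]$ is finite flat, and its geometric fibres all have the same number of points. So specialization of its geometric points is surjective, hence bijective. Since $\ell P(t_0)=0$, we get $\ell P|_C=0$. Thus $\ell P$ vanishes at every closed point of $T$, so $\ell P=0$. This contradiction proves the claim.

Restrict the family to the normalization of such a curve and compactify. We obtain $f:\mathcal X\to C$ over $\overline{\mathbb F}_p$, with $C$ a smooth projective curve and $\mathcal X$ normal and projective. We may arrange that $P$ extends to a Cartier divisor: write it as a difference of very ample divisors and compactify using both embeddings. The class $P$ is not torsion on the generic fibre.

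Let $X_1$ be the geometric generic fibre of $f$, and let $N_1$ be the specialization of $N$ to it. A specialization of points of $T$ is realized by a discrete valuation ring, so Theorem A gives $\kappa_\sigma(X_1)=0$. Thus $N_1\equiv K_{X_1}\equiv N_\sigma(K_{X_1})$. Since $N_1$ is effective, $N_1\ge N_\sigma(K_{X_1})$. Hence $N_1=N_\sigma(K_{X_1})$.

*Step 2: $P+f^*G$ is pseudo-effective for some divisor $G$ on $C$.* Let $\overline N$ be the closure in $\mathcal X$ of the divisor induced by $N$ on the generic fibre. Then
$$mK_{\mathcal X/C}\sim m\overline N+P+Z$$
with $Z$ vertical. Choose $G$ with $f^*G\ge Z$, and an ample Cartier divisor $H''\ge m\overline N$.

By Theorem B and Lemma 2.3(2), there are a fixed ample Cartier divisor $H'$ and effective divisors
$$E_i\sim imK_{\mathcal X/C}+H'\qquad(i\ge1).$$
Restrict to $X_1$ and use the definition of $N_\sigma$. This gives $E_i\ge(1-\delta_i)\,im\overline N$, for rational numbers $\delta_i\geq 0$ tending to $0$. Consequently
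$$P+f^*G+\tfrac1iH'+\delta_iH''$$
is $\mathbb Q$-linearly equivalent to an effective divisor. Let $i\to\infty$.

*Step 3: the Hodge index theorem.* Take a smooth projective alteration $\pi:\mathcal X'\to\mathcal X$ [dJ]. Let $h$ be an ample class on $\mathcal X'$, and let $\varphi$ be the pull-back of the class of a point of $C$. The divisor $L=\pi^*(P+f^*G)$ is pseudo-effective, and $L\cdot\varphi\cdot h^{n-1}=0$.

Both $P_\sigma(L)$ and $N_\sigma(L)$ meet $\varphi\cdot h^{n-1}$ non-negatively, so both intersection numbers vanish. In particular, $N_\sigma(L)$ is vertical. Also $P_\sigma(L)^2\cdot h^{n-1}\ge0$, since $P_\sigma(L)$ is a limit of movable classes.

The form $(\alpha,\beta)\mapsto\alpha\cdot\beta\cdot h^{n-1}$ on $N^1(\mathcal X')_{\mathbb R}$ has signature $(1,\rho-1)$, and $\varphi$ is a nonzero isotropic vector. Hence $P_\sigma(L)$ is numerically proportional to $\varphi$.

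Thus $\pi^*P$ is numerically equivalent to a vertical $\mathbb R$-divisor, and so to a vertical $\mathbb Q$-divisor. Over $\overline{\mathbb F}_p$, numerically trivial line bundles are torsion. So $\pi^*P$ is $\mathbb Q$-linearly equivalent to a vertical divisor. Pushing forward shows that $P$ is torsion on the generic fibre of $f$, a contradiction. ∎

*Proof of Theorem D.* Assume that $\kappa_\sigma(X)=0$, and let $a:X\to A$ be the Albanese morphism. Proposition 6.1 gives $\kappa(X)=0$. In particular $\kappa_\sigma(K_X|_{X_\eta})\ge0$, so Theorem C gives $\dim(a(X)/A_0)=0$. Thus $a(X)$ is a translate of an abelian subvariety. It generates $A$, so $a$ is surjective. Since $b_1(X)=2\dim A$, this proves (1).

If moreover $b_1(X)=2\dim X$, then $a$ is generically finite. By [HPZ, Theorem 0.2], a smooth projective variety with $\kappa=0$ and generically finite Albanese morphism is birational to an abelian variety.

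Conversely, a birational map from $X$ to an abelian variety is a morphism $a:X\to A$, and it is the Albanese morphism. So $b_1(X)=2\dim X$. The divisor $K_X$ is effective and $a$-exceptional. Hence $h^0(mK_X+H)\le h^0(A,a_*H)$ for all $m$ and $H$, where $a_*H$ is the push-forward divisor. So $\kappa_\sigma(X)=0$. ∎
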